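# The scaling limit of random walk on critical percolation clusters of random triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider critical site percolation on a Boltzmann triangulation with a long black boundary. We prove that the boundary cluster, with its effective resistance metric and counting measure, has a scaling limit, and that random walk on it converges to a diffusion. In particular the resistance exponent exists. We deduce that the half-planar incipient infinite cluster has a spectral dimension, lying in $[7/5,14/9)$. The proof uses neither SLE nor Liouville quantum gravity.

## 1. Introduction

Triangulations are planar and may have loops and multiple edges. A *disk* of perimeter $\ell$ is a triangulation of a simple $\ell$-gon, with black boundary vertices and black or white inner vertices. It is sampled with probability proportional to $\mathsf t^{\#\text{inner vertices}}$, where $\mathsf t=1/(24\sqrt3)$. A single edge counts as a triangulation of the 2-gon. This is critical site percolation on the critical Boltzmann triangulation.

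Let $\mathcal C_\ell$ be the black cluster of the boundary, $o$ a boundary vertex, and $R$ the effective resistance on $\mathcal C_\ell$. Let $a_\ell$ be the mean resistance between two boundary vertices that are $\lfloor \ell/2\rfloor$ steps apart. The random walk $X$ crosses each edge of the cluster at rate one.

**Theorem 1.** *The sequence $a_\ell$ is regularly varying, with index $\zeta\in(1/2,3/4]$. As $\ell\to\infty$,*
$$\big(\mathcal C_\ell,\ a_\ell^{-1}R,\ \ell^{-7/4}\#,\ o\big)\longrightarrow(\mathcal C,R,\mu,o)$$
*in law for the rooted Gromov–Hausdorff–Prokhorov topology. Almost surely the limit is a compact resistance metric space with more than one point, and $\mu$ has full support. Jointly, the walk $(X_{t\ell^{7/4}a_\ell})_{t\ge0}$ started at $o$ converges to the process associated with $(\mathcal C,R,\mu)$, which has continuous paths.*

The last statement means that the spaces can be coupled and isometrically embedded in a common space so that the quenched laws of the walks converge almost surely.

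A triangulation with a black boundary that need not be simple is a Galton–Watson tree of disks (§2.1). Let $\mathcal C_\infty$ be the cluster obtained by using Kesten's tree instead. It is the local limit, seen from the boundary, of a critical cluster with a long outer boundary. Richier [Ri] showed that the half-planar incipient infinite cluster is such a tree of disks. Let $p_t$ be the quenched return probability of the walk at the root of $\mathcal C_\infty$.

**Theorem 2.** *In probability as $t\to\infty$,*
$$-\frac{2\log p_t}{\log t}\longrightarrow d_s=\frac{14}{7+4\zeta}\in\Big[\frac75,\frac{14}9\Big).$$
*In particular $d_s$ is not the Alexander–Orbach value $4/3$.*

**Previous work.** Archer [Ar] computed the random walk exponents of decorated Galton–Watson trees, assuming that the inserted graphs have a resistance exponent. Her motivating example is the critical cluster of a random triangulation. There the inserted graphs are the $\mathcal C_\ell$, and the existence of that exponent was open.

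The outer boundary and the volume of these clusters were studied in [CK, BCM]. For the related bipartite stable maps, Curien and Marzouk [CM] proved subdiffusivity and a resistance lower bound from cut edges. Curien, Miermont and Riera [CMR] found the scaling limit of the graph distance on those maps.

Scaling limits for walks on critical clusters are known on hyperbolic triangulations [ArC] and in high dimensions [CCF], where the limits are trees. On the triangular lattice, Đanković, Markering, Miller and Yuan [DMMY] proved convergence using the CLE theory of [AMY, MY]. Their bounds do not exclude $d_s=4/3$. Bäumler and Hutchcroft [BH] obtained resistance exponents for a class of exactly self-similar spaces. None of these results covers the present model. To my knowledge, even tightness of its resistance metric is new.

We do not compute $\zeta$, and we do not identify $\mathcal C$ with the stable gasket of [CMR].

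**Method.** Deleting boundary edges cuts a disk into smaller independent disks. With a suitable deletion rule, each macroscopic piece meets the rest at finitely many points, and the small pieces have negligible total resistance (§§2–4). Each contact point is in series with a long, essentially i.i.d. string of disks. A law of large numbers along these strings lets us compare two clusters of very different sizes (§5). Comparing two candidate limits on pieces where their ratio is favourable is an idea of Gwynne and Miller [GM], used for resistances in [MY].

**Conventions.** The constants $c,C$ may change from line to line, and sums over $t$ run over powers of two. The perimeter of $U$ is $|U|$. A statement holds *with high probability* (w.h.p.) if, for every $\xi>0$, its unspecified constants can be chosen so that it has probability at least $1-\xi$ for all large $\ell$.

## 2. Deleting one edge

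### 2.1 Trees of disks

Let $Z_\ell$ be the total weight of disks of perimeter $\ell$, and $\varphi(\ell)$ their mean number of inner vertices. Put $q_k=12^{-k}Z_{k+1}$ and $\theta=12\mathsf t$. The known enumeration ([AC], [CLG, §6]) gives
$$\frac\theta x+\sum_{k\ge0}q_kx^k=\frac12+\theta\,\frac{(1-x)^{3/2}}x,\qquad q_k\sim ck^{-5/2},\qquad\varphi(\ell)\sim c\ell^2.\tag1$$

Consider a triangulation with a monochromatic, not necessarily simple boundary, rooted at a boundary corner. It is coded by a plane tree. A node with $\ell\ge1$ children stands for a disk of perimeter $\ell$, its children stand for what is attached at the $\ell$ corners, and a leaf stands for nothing. The boundary length is the number of nodes minus one.

By (1), $\nu(0)=2\theta$ and $\nu(\ell)=2q_{\ell-1}$ define a critical offspring law. Give weight $\mathsf t$ to every vertex. The triangulations coded by a tree with $j+1$ nodes then have total weight $2^{-j}/24$ times its Galton–Watson probability. So the total weight for boundary length $j$ is
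$$W_j=2^{-j}\,\mathbb P(I_1=j+1)/24,$$
where $I_k$ is the number of nodes in $k$ independent trees. By standard stable limit theorems, $\mathbb P(I_1=j)\sim cj^{-5/3}$, and $I_k/k^{3/2}$ converges in law with bounded negative moments of all orders.

An inner face of the cluster of degree $i$ either is a black triangle, or contains a ring of $i+j$ bicoloured triangles around a triangulation with a white boundary of length $j$ [CK]. Its contents have total weight
$$2^i\omega(i):=\mathbf 1_{i=3}+\sum_j\binom{i+j-1}jW_j .$$
The negative binomial law concentrates at $j\approx i$, so $\omega(i)\sim ci^{-5/3}$. Hence
$$g(V):=\theta^{-1}\,\mathbb E\,\omega(I_{V+1})\sim cV^{-5/2}.$$

### 2.2 Necklaces

A *step* deletes a chosen boundary edge, the *root edge*. Its endpoints are then joined by a chain of blocks of the cluster, where a block is a maximal 2-connected subgraph or a bridge. We call this chain the *necklace*. Each block, with everything it encloses, is a *bead*, and its two ends in the chain are its *junctions*.

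A bead has *type* $(u,v)$ if its boundary consists of an *outer arc* of length $u\ge1$ on the old boundary and an *inner arc* of length $v\ge1$. Put $V=\sum v_i$. The rest of the cluster is a forest of $V+1$ *pendant* trees of disks, hanging from the corners of the cycle formed by the inner arcs and the root edge.

Multiplying weights shows that a sequence of types with $\sum u_i=\ell-1$ has probability
$$\frac{g(V)}{q_{\ell-1}}\prod_i b(u_i,v_i),\qquad b(u,v):=\frac{q_{u+v-1}}\theta.\tag2$$
Given the types, the forest is a Galton–Watson forest biased by $\omega(\text{number of nodes})$. Given also the forest, the beads and pendant disks are independent disks. For $\ell=1$ the necklace is empty, and a disk consisting of one edge leaves nothing.

By (1), $\sum b(u,v)x^u=1-\sqrt{1-x}$, so $b$ is a probability law. A *free string* is a sequence of independent beads with types of law $b$, joined in series.

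Let $G=\sum_{n\ge0}b^{*n}$ and $G_t(a)=\sum_vG(a,v)e^{-v/t}$. We claim that, for $t\ge1$,
$$G_t(a)\le C(1+a)^{-1/2}\min(1,t/a)^2.\tag3$$
The generating function gives $G_t(a)\le C(1+a)^{-1/2}$ and $\sum_aG_t(a)\le C\sqrt t$. The function $f(u)=u\sum_vb(u,v)e^{-v/t}$ satisfies $f(u)\le Ctu^{-3/2}$ and $\sum f\le C\sqrt t$. Moreover $aG_t(a)=(G_t*G_t*f)(a)$, and in this convolution one argument is at least $a/3$. So if $G_t(a')\le At^2a'^{-5/2}$ for $a'<a$, then $G_t(a)\le t^2a^{-5/2}(C+CAt/a)$. Induction over $a\ge2Ct$ proves (3).

Now fix a *target* edge at boundary distance at least $\ell/3$ from the root edge. The bead containing it is the *main* bead, with perimeter $\ell'$ and inner length $v_*$. The other beads are *side* beads.

**Lemma 3.** *Let $\ell\ge12$.*

*(a) The probability that the first $n$ beads have given types, with $\sum u_i\le2\ell/3$, is at most $C(v_1+\dots+v_n)^{-1/2}\prod b(u_i,v_i)$.*

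*(b) The expected number of side beads of type $(u,v)$ that start at outer distance $a$ from the root edge is at most $Cb(u,v)(1+a)^{-1/2}(a+v)^{-1/2}$. The same holds for beads with $a+u\le 2\ell/3$.*

*(c) $\mathbb P(V>t)\le Ct^{-1/2}\min(1,\ell/t)^2$, and $\mathbb P(\ell'\le\eta\ell)\le C\sqrt{\eta/\ell}$ for $\eta\le1/10$.*

*Proof.* For (a), put $w=v_1+\dots+v_n$. The remaining outer length is some $a'\ge\ell/4$, and the remaining beads contribute at most $C\ell^{5/2}\sum_{t\ge w}t^{-5/2}G_t(a')\le Cw^{-1/2}$. Part (b) follows from (a) and the bound $\sum_{t\ge v}t^{-1/2}G_t(a)\le C(1+a)^{-1/2}(a+v)^{-1/2}$.

For (c), we have $\mathbb P(t/2<V\le t)\le C\ell^{5/2}t^{-5/2}G_t(\ell-1)$. If $\ell'\le\eta\ell$, both side chains have outer length of order $\ell$. This has probability at most
$$C\ell^{5/2}\sum_{u\le\eta\ell}u\cdot u^{-3/2}\sum_tt^{-5/2}\ell^{-1}\min(1,t/\ell)^4\le C\sqrt{\eta/\ell}.\qquad\square$$

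### 2.3 The half-plane step

Let $\mathbb P_\infty$ give weight $\theta^{-1}g(V)\prod_{\rm side}b$ to two side chains and an integer $v_*\ge1$. By (2), a step in a disk has density $q_{\ell'-1}/q_{\ell-1}$ with respect to $\mathbb P_\infty$, on the event that the chains do not reach the target.

The measure $\mathbb P_\infty$ describes the following exploration of the half-plane triangulation with black boundary [AC]. Peel the root edge. Then, while the boundary contains white vertices, peel the edge to the right of the rightmost one. Each peeling reveals a new vertex of a given colour with probability $\theta$, and swallows $k$ edges on a given side with probability $q_k$. In a disk the same exploration reveals the main bead, and its probabilities differ by the factor $q_{\ell'-1}/q_{\ell-1}$. By (1), the number of white boundary vertices is a centred random walk. So the exploration stops, and $\mathbb P_\infty$ is a probability law.

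Let $O^-,O^+$ be the outer lengths of the left and right chains. The *size* of the step is $s=O^-+O^++V$. From (3), $\sum_aaG_t(a)\le Ct^{3/2}$ and $\sum_{a<d}G_t(a)\le C\sqrt{d\wedge t}$. Summing over at most $t$ values of $v_*$ gives
$$\mathbb E_\infty[s;\ t/2<V\le t,\ O^+<d]\le C\sqrt{d\wedge t}\qquad(1\le d\le\infty).\tag4$$
In particular $\mathbb P_\infty(s>t)\le Ct^{-1/2}$.

Divide lengths by $\ell$ and numbers of beads by $\sqrt\ell$. A free string then converges to a two-dimensional driftless subordinator with Lévy measure $c(u+v)^{-5/2}du\,dv$. By Riemann sums, $\sqrt\ell\,\mathbb P_\infty$ converges on each set $\{V>\varepsilon\ell\}$ to a scale-covariant measure $\mathbf n$. Under $\mathbf n$, two independent such subordinators are run for Lebesgue-distributed times, $v_*$ is Lebesgue-distributed, and the result is weighted by $cV^{-5/2}$.

**The deletion rule.** The next root edge is the first or the last edge of the inner arc of the main bead, chosen by a fair coin $\chi\in\{0,1\}$. Consider a vertex at distance $d\ge1$ to the right of the root edge. It is *swallowed* if $O^+\ge d$, and we then put $d'=0$. Otherwise its new distance is $d'=d-O^++\chi(v_*-1)$. The left side is symmetric.

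**Lemma 4.** *There is $\sigma_0\in(1/2,3/4)$ with the following property. For $1/2<\sigma\le\sigma_0$, under i.i.d. $\mathbb P_\infty$-steps, the successive distances $d_j$ of a vertex satisfy*
$$\mathbb P_\infty(\sup_j d_j\ge y)\le C(d/y)^\sigma,\qquad\mathbb E_\infty\sum_jd_j^{\sigma-1/2}\le Cd^\sigma.$$

*Proof.* During the peeling, follow the distance from the vertex to the right endpoint of the peeled edge. It is a random walk with steps $+1$ and $-k$ of probabilities $\theta$ and $q_k$, and it stays put otherwise. Its minimum is $d-O^+$ and its final value is $d-O^++v_*-1$.

By (1), $h(d)=[x^{d-1}](1-x)^{-3/2}\sim c\sqrt d$ is harmonic for this walk killed on leaving the positive integers. So $\mathbb E_\infty[h(d')\mid\chi=1]\le h(d)$. Since $\mathbb P_\infty(O^+<d,\,v_*\ge2d)\ge cd^{-1/2}$, the ratio $Y=h(d')/h(d)$ has $\mathbb E_\infty Y\le1-cd^{-1/2}$.

We have $Y\le1+V/d$ and $Y\le C(1+V/d)^{1/2}$. Hence (4) gives $\mathbb E_\infty[Y^p\log^+Y]\le Cd^{-1/2}$ for $1\le p\le3/2$. Since $Y^p\le Y+(p-1)Y^p\log^+Y$, we get $\mathbb E_\infty Y^{2\sigma}\le1-c'd^{-1/2}$ for $\sigma$ close to $1/2$. Both claims follow by optional stopping. $\square$

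The coin is what makes $\sigma>1/2$ possible.

## 3. The branching decomposition

### 3.1 Rounds

A *round* in a rooted disk of perimeter $\ell>100$ proceeds as follows. Fix the target opposite the root edge, and take $\Theta$ uniform on $[1/20,1/10]$. Perform steps in the successive main beads, using the deletion rule. Stop at the first $N$ with $s_1+\dots+s_N>\Theta\ell$. For $\ell\le100$ a round is a single step.

The *necklace children* are the side beads of all steps and the last main bead. Each is rooted at the middle edge of its inner arc. The *pendant children* are the pendant disks of all steps, rooted opposite their attachment vertices. Given the round, the children are independent disks.

Relative to i.i.d. $\mathbb P_\infty$-steps, the round has density $q_{\ell_N-1}/q_{\ell-1}$ on the event that the target is not swallowed. Here $\ell_N$ is the perimeter of the last main bead. Before the last step the density is bounded. The variable $N/\sqrt\ell$ has a uniform exponential tail, so by Lemma 3(c) the full densities are uniformly integrable.

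Let $\ell_i$ denote the perimeters of the children. Let $\mathcal H_\sigma$ be the largest value of $\sum\ell_i^\sigma$ along a branch of a pendant tree of the round.

**Lemma 5.** *Let $1/2<\sigma<1$ and $3/2<p\le2$. There is $\rho<1$ such that, for all $\ell$,*
$$\mathbb E\sum_{\rm all}\varphi(\ell_i)\le\rho\varphi(\ell),\qquad\mathbb E\sum_{\rm necklace}\ell_i^\sigma\le C\ell^\sigma,\qquad\mathbb E\Big(\sum_{\rm all}\ell_i^p\Big)^{2/p}+\mathbb E\,\mathcal H_\sigma^{2/\sigma}\le C\ell^2.$$

*Proof.* The children have disjoint interiors. With probability bounded below, the round meets a face with $V\asymp\ell$ whose white boundary has length of order $\ell^{3/2}$. With probability bounded below, the conditioned tree coding the white side contains a disk of perimeter at least $c\ell$. That disk has on average at least $c\ell^2$ inner vertices, and they belong to no child. This proves the first bound. For bounded $\ell$, one white vertex suffices.

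The second bound follows from Lemma 3(b) and $\mathbb EN\le C\sqrt\ell$. Also $\sum_{\rm necklace}\ell_i\le\ell+\sum_jV_j$, which has $L^2$ norm at most $C\ell$ by Lemma 3(c).

For the pendant disks, first take $k\le T$ unbiased trees. We claim that
$$\mathbb P\Big(\max\ell_i\le T,\ \text{ and }\ \sum\ell_i^p>xT^p\text{ or }\mathcal H_\sigma>xT^\sigma\Big)\le Ce^{-cx}.\tag5$$
For the sum, read the offspring numbers in depth-first order until one exceeds $T$. Since $p>3/2$, for small $c$ we have $\sum_{j\le T}\nu(j)e^{c(j/T)^p}\le1-\nu(T,\infty)/2$, and a geometric series gives the bound.

For the height, use the many-to-one formula. The ancestors of a node have i.i.d. size-biased perimeters, with tail of order $t^{-1/2}$. Consider the nodes with perimeter in $(t/2,t]$ that have exactly $n$ ancestors in this range and none above $T$. Their expected number is at most $C(k/t)e^{-cn\sqrt{t/T}}$. Take $n=\lceil x(T/t)^{\sigma'}\rceil$ with $1/2<\sigma'<\sigma$, and sum over $t\le T$.

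Now include the bias. A node of perimeter above $T/2$ has at least $T/2$ independent subtrees, so $\mathbb E[\omega(I_k)^2;\max\ell_i>T/2]\le CT^{-5}$. Also $\mathbb E\omega(I_k)\asymp k^{-5/2}$. By Cauchy–Schwarz, the event in (5), restricted to $\max\ell_i>T/2$ when $T>k$, has biased probability at most $C(k/T)^{5/2}e^{-cx/2}$. Summing over $T=2^jk$ bounds both moments by $Ck^2$ for one forest. Minkowski's inequality over the steps finishes the proof. $\square$

By Jensen's inequality, $\mathbb E\max_i\ell_i^\sigma\le\rho'\ell^\sigma$ for large $\ell$, with $\rho'<1$.

### 3.2 Terminals, diagrams and leads

Until §6, "child" and "descendant" refer to necklace children only. We rank children by decreasing perimeter, so each descendant has a finite word as its *address*.

A disk $U$ may carry a finite set of $k(U)$ boundary vertices, called *terminals*. The terminals of a bead are its two junctions, together with the terminals of the peeled disk that lie strictly inside its outer arc. The latter are *inherited*. A terminal of a descendant of $U$ is *old* if it is inherited from $U$ through all steps, and *new* otherwise.

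A current between terminals of $U$ avoids the pendant trees, and it enters a descendant only at its terminals. The *flux* $\phi$ into a disk is the vector of net currents entering at its terminals.

A disk is *$A$-spread* if it has at most $A$ terminals, and its terminals and root edge are pairwise at boundary distance at least $|U|/A$.

Given $r$, *retain* the $r$ largest children of a round. The other children and the deleted edges form the *dust*. The *$r$-diagram* records:

- the perimeters of the retained children, and the positions of their terminals relative to their root edges, divided by $\ell$;
- which terminals of $U$ they inherit;
- the partition of their terminals and those of $U$ into classes connected through the dust.

Let $y$ be a new terminal of a descendant $U'$. A *lead* of $y$ is a string of consecutive side beads of one necklace, starting at $y$, with two properties. First, it contains no terminal of the disk being peeled and no endpoint of its root edge. Second, every non-pendant edge at $y$ lies in $U'$ or in the first bead of the string. The whole flux into $U'$ at $y$ then passes through each bead of the lead.

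**Proposition 6.** *Let $\ell\to\infty$, with a fixed number of terminals whose rescaled positions converge.*

*(a) For each $r$, w.h.p. the new terminals and the root edge of each retained child are pairwise at distance at least $\eta\ell$, and each new terminal has a lead of $\lfloor\eta\sqrt\ell\rfloor$ beads.*

*(b) If the disks are $A$-spread, their diagrams converge in law, jointly in $r$. W.h.p. the retained children are spread. When $r$ is large, w.h.p. every terminal of $U$ is inherited by a retained child.*

*Proof.* The density of the round is uniformly integrable and is an almost surely continuous function of the limiting steps. So we may work with i.i.d. $\mathbb P_\infty$-steps. Placed at times $j/\sqrt\ell$, they converge to a Poisson process of intensity $dt\otimes\mathbf n$. By (4), their partial sums converge too. The limiting sum of sizes crosses $\Theta$ by a jump, and the limiting children have distinct perimeters. Hence the last step and the steps containing retained children converge. Call these finitely many steps *marked*.

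*Following one point.* In the limit, take a point at positive distance from the root edge. Each time its distance has halved, scale invariance gives it a fixed chance of being swallowed before the distance halves again. So its distance stays bounded below until it is swallowed. The closed range of a driftless stable subordinator almost surely misses a given point. The point therefore lies strictly inside the outer arc of a bead at each step, including the step that swallows it. It follows that its discrete trajectory, and its position in the bead that receives it, converge.

*Small terminals.* Fix $\varepsilon>0$. Call a junction of a main bead *small* if its step has size at most $\varepsilon\ell$. Also call small any terminal of $U$ whose rescaled position converges to the root edge. By Lemma 4, the probability that some small terminal ever reaches distance $\eta\ell$ is at most $C\eta^{-\sigma}\varepsilon^{\sigma-1/2}+o(1)$.

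The other terminals of $U$ and of main beads are boundedly many. Each is either an endpoint of the next root edge, or starts at a positive limiting distance and can be followed as above.

In a limiting marked step, infinitely many beads accumulate on both sides of the root edge. For small $\eta$, therefore, w.h.p. every bead within distance $\eta\ell$ of that edge is a dust side bead. Taking $\varepsilon$ much smaller than $\eta$, w.h.p. every small terminal is swallowed before the next marked step, or at that step by the dust segment containing its root edge.

*The partition.* Call the root edge and side beads of a step its *ear*. Ears are connected, and by the deletion rule consecutive ears share a vertex. So the ears between two marked steps, together with the root segment of the later one, form a single connected set of dust. The retained children cut the marked necklaces into finitely many further segments.

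Pieces from different steps meet only at junctions of main beads. A small junction joins one of the connected sets just described to itself. Thus, w.h.p., the diagram is determined by the marked steps and the terminals that are not small, and these converge. Letting $\varepsilon\to0$ proves convergence of the diagrams. Terminals born at different steps have distinct limits, because the older lies strictly inside an outer arc when the younger is born. This gives (b) and the separation claim in (a).

*Leads.* A new terminal $y$ of a retained child is born as a junction of a macroscopic bead. In the limit, the chain beyond $y$ has positive duration. When $y$ is born, the other terminals that are not small are at positive distance from it. After decreasing $\varepsilon$, the small ones are near the root edge and away from $y$. So the first $\lfloor\eta\sqrt\ell\rfloor$ beads beyond $y$ form a lead when $\eta$ is small. $\square$

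**Lemma 7.** *Fix $A$, $\xi>0$ and a finite set $\mathcal T$ of addresses. There are $K,\eta$ such that every large disk with at most $A$ terminals has an event $E$, of probability at least $1-\xi$, with the following properties.*

*(a) On $E$, the strict descendants in $\mathcal T$ have at most $K$ new terminals in total. In each descendant, the new terminals and the root edge are $\ell/K$ apart. Each new terminal has a lead of $\lfloor\eta\sqrt\ell\rfloor$ beads.*

*(b) For every set $\mathcal B$ of strings, $\mathbb P(E,\text{ one of these leads is in }\mathcal B)\le K\,\mathbb P(\text{a free string is in }\mathcal B)$.*

*(c) Suppose the disk is $A$-spread and $\mathcal T$ is large enough in terms of $A,\xi$. Then on $E$, every current in the disk with flux $\phi$ sends at least $\|\phi\|_\infty/K$ through one of these leads.*

*Proof.* Part (a) follows by iterating Proposition 6 and its proof. Uniformity in the positions of the terminals follows by compactness.

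For (b), shrink $E$ so that the following hold for some $K_1$. The relevant rounds have perimeter in $[\ell/K_1,K_1\ell]$ and density at most $K_1$. The relevant steps have $V\in[\ell/K_1,K_1\ell]$ and at most $K_1\sqrt\ell$ beads. Each lead starts at the main bead or at a bead of perimeter at least $\ell/K_1$.

Under $\mathbb P_\infty$, such a step has weight $O(\ell^{-5/2})$ times the law of two free strings. There are $O(\ell^2)$ choices of $v_*$ and of the two string lengths. There are $O(\sqrt\ell)$ positions for the starting bead, each with probability $O(\ell^{-1/2})$ of being large, independently of the beads next to it. So the expected number of such leads in $\mathcal B$ is $O(\ell^{-1/2})\,\mathbb P(\text{a free string is in }\mathcal B)$ per step. Now sum over the steps.

For (c), follow the descendants that inherit a terminal $x$. By Lemma 5 and Proposition 6(b), w.h.p. one of them has address in $\mathcal T$ and perimeter less than $\ell/A$. All root edges after the first lie on inner arcs, so this descendant meets the original boundary in an arc. It therefore inherits no other terminal. The flux $\phi(x)$ must leave it through its new terminals. $\square$

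### 3.3 Weights

Fix $\sigma\in(1/2,\sigma_0]$ and put $w(U)=k(U)|U|^\sigma$. Let $\mathcal L_\varepsilon(U)$ consist of the first descendants of $U$, along each line of descent, with perimeter at most $\varepsilon|U|$. Write $k^{\rm new}$ for the number of new terminals.

**Lemma 8.** *Let $1/2<\sigma'<\sigma$, fix $\varepsilon<1$, and let $\ell=|U|$ be large.*

*(a) The variables $\ell^{-\sigma}\sum_{U'\in\mathcal L_\varepsilon}k^{\rm new}(U')|U'|^\sigma$ are uniformly integrable. The terms with $|U'|\le\delta\ell$ contribute at most $C_\varepsilon\delta^{\sigma-\sigma'}$ to the mean.*

*(b) The members of $\mathcal L_\varepsilon$ that have an old terminal have expected total weight at most $C\varepsilon^{\sigma-\sigma'}w(U)$.*

*Proof.* We first treat one round. The two junctions of each child are handled by Lemma 5. Consider a junction of an intermediate main bead, born at distance $d$ from the root edge. We claim that the child inheriting it has $\mathbb E|U'|^\sigma\le Cd^\sigma$, in the sense that this bound may be summed over the steps with $s_1+\dots+s_n\le\ell/10$.

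When the terminal is at distance $d_j$, Lemma 3(b) bounds the contribution of the side beads of the next step by
$$C\sum_{a<d_j}(1+a)^{-1/2}\sum_v(a+v)^{-1/2}\sum_{u>d_j-a}(u+v)^{\sigma-5/2}\le Cd_j^{\sigma-1/2}.$$
The density before the last step is bounded, so Lemma 4 bounds the sum over $j$ by $Cd^\sigma$.

Otherwise the terminal ends in the last main bead. That bead then contains the arc from the terminal to the target, so the density is again bounded. Its perimeter is at most $2\ell+s_N$. By (4), $\mathbb E_\infty[s^\sigma;O^+<d]\le Cd^{\sigma-1/2}$. Hence $\mathbb E_\infty\sum's_j^\sigma\le Cd^\sigma$, where $\sum'$ runs over the steps that the terminal survives. Since $\Theta$ is uniform, the probability that step $N$ is one of these is at most $C\,\mathbb E_\infty\min(1,\sum's_j/\ell)\le C(d/\ell)^\sigma$. This proves the claim.

Since $d$ is at most the size of the step of birth, terminals born at steps of size at most $\delta\ell$ contribute at most $C\delta^{\sigma-1/2}\ell^\sigma$ to the mean. There are at most $1/\delta$ other intermediate junctions, and $\ell^{-1}\sum\ell_i$ is bounded in $L^2$. Children of perimeter at most $\delta\ell$ contribute little, by Lemma 5 with exponent $\sigma'$. So $\ell^{-\sigma}\sum_ik_i^{\rm new}\ell_i^\sigma$ is uniformly integrable.

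For (a), let $Y_n$ be the sum of $k^{\rm new}|U'|^\sigma/\ell^\sigma$ over the generation-$n$ descendants whose strict ancestors all have perimeter above $\varepsilon\ell$. By induction, each $Y_n$ is uniformly integrable. Each terminal is inherited by at most one child, so Lemma 5 gives $\mathbb EY_{n+1}\le\rho'\mathbb EY_n+C_\varepsilon\rho^n$. Hence $\sum_nY_n$ is uniformly integrable. Using the exponent $\sigma'$ gives the second claim of (a).

For (b), let $U_n$ be the descendants inheriting a given terminal, stopped at $\mathcal L_\varepsilon$. Put $y_n=\ell^{-\sigma'}\mathbb E[(1+k^{\rm new}(U_n))|U_n|^{\sigma'}]$. Then $y_{n+1}\le\rho'y_n+C\rho'^n$, so $\sum y_n\le C$. On $\mathcal L_\varepsilon$ we have $|U'|^\sigma\le(\varepsilon\ell)^{\sigma-\sigma'}|U'|^{\sigma'}$. Sum over the terminals of $U$. $\square$

## 4. Resistance estimates up to constants

Let $\Lambda(m)$ be the mean resistance across a bead of a free string, conditioned to have perimeter in $(m,2m]$. For a disk $U$, let $D(U)$ be the largest resistance in $U$ between two boundary vertices. Let $S(U)$ be $N$ plus the sum of the resistances across the side beads of its round.

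**Proposition 9.** *There is $\sigma_1>1/2$ such that the following hold.*

*(a) $\Lambda(m')\ge c(m'/m)^{\sigma_1}\Lambda(m)$ for $m'\ge m\ge1$, and $\Lambda(2m)\le C\Lambda(m)$.*

*(b) $\|D(U)\|_p+\|S(U)\|_p\le C_p\Lambda(|U|)$ for every $p<\infty$.*

*(c) Fix $\eta$ and $A$. W.h.p. a free string of $\lfloor\eta\sqrt\ell\rfloor$ beads has resistance at least $c\Lambda(\ell)$. W.h.p., in an $A$-spread disk, every current with flux $\phi$ has energy at least $c\Lambda(\ell)\|\phi\|_\infty^2$.*

*In particular $a_\ell\asymp\Lambda(\ell)$.*

*Proof.* **Growth.** Let $\lambda(n)$ be the median resistance of a free string of $n$ beads. A string of $jn$ beads has resistance below $\lambda(n)$ with probability at most $2^{-j}$. Also $\lambda(n')\ge c(n'/n)\lambda(n)$ for $n'\ge n$. By Lemma 7, w.h.p. every current in an $A$-spread disk satisfies
$$\text{energy}\ge c\,\lambda(c\sqrt\ell)\,\|\phi\|_\infty^2.\tag6$$

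Take a string of $Jn$ beads, with $n$ large, and take $m=4^j$ with $n\le c\sqrt m\le n\sqrt J$. By (6), the number of beads with $u,v\in[m,2m]$ and resistance at least $c'(\sqrt m/n)\lambda(n)$ is binomial with mean at least $c'Jn/\sqrt m\ge c''\sqrt J$. So each of these $\asymp\log J$ scales contributes at least $cJ\lambda(n)$, except with probability $e^{-c\sqrt J}$. For a fixed large $J$ we obtain $\lambda(Jn)\ge2J\lambda(n)$. Hence there is $\sigma_1\in(1/2,1)$ with
$$\lambda(n')\ge c(n'/n)^{2\sigma_1}\lambda(n)\qquad(n'\ge n).\tag7$$

**Second moment.** Let $R(k,v)$ be the resistance across a bead of type $(k,v)$. Put
$$M_p(k)=\sup_v\|R(k,v)\|_p\le k,\qquad M_p^*(k)=\max_{j\le k}(k/j)^{\sigma_1}M_p(j).$$
The function $M_p$ is subadditive, so $M_p^*(2k)\le4M_p^*(k)$. Call $k$ a *record* if $M_p(k)=M_p^*(k)$. At a record we may restrict the supremum to $v\ge k$, because $R(k,v)$ and $R(v,k)$ have the same law.

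Take a large record $k$, write $M=M_p(k)$, and perform one step at the edge just before the arc of length $k$. Then
$$R(k,v)\le R_1+\dots+R_n+R'.$$
Here the $R_i$ belong to the beads whose outer arcs lie within this arc, and $R'$ is the resistance along the remaining part of it. These terms are conditionally independent.

Expand the $p$-th power, for an integer $p\ge2$. Let $x_i$ be the fractions of the arc covered by the terms. They sum to one, and with probability at least $ck^{-1/2}$ they are all at most $3/4$. Since $p\sigma_1>1$, the pure powers contribute at most
$$M^p\,\mathbb E\sum x_i^{p\sigma_1}\le M^p(1-ck^{-1/2}).\tag8$$

For the mixed terms, apply Lemma 3(b) to the first bead involved. By Lemma 3(a), the later beads can be treated as free. A free string has on average $O(\sqrt k)$ beads within outer length $k$, and $\sum_{u\le k}u^{-3/2}(u/k)^{\sigma_1}\le Ck^{-1/2}$. So for $p=2$ the mixed terms total at most $CMQ$, where
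$$Q=\sum_{u\le k}\sum_vb(u,v)\log(2+k/v)\,\mathbb ER(u,v).$$
With (8), this gives $Q\ge cMk^{-1/2}$.

For small $\eta$, the terms with $u\le\eta k$ contribute at most half of this lower bound. Given $\eta k<u\le k$, the logarithm has bounded moments and the resistance has $L^2$ norm at most $M$. By the Paley–Zygmund argument, a free bead has resistance at least $cM$ with probability at least $ck^{-1/2}$. Therefore $M\le C\lambda(C\sqrt k)$ at records. By (7), $M_2^*(k)\le C\lambda(C\sqrt k)$ for all $k$.

Conversely, truncating at $u\le Cn^2$ and using Markov's inequality gives $\lambda(n)\le CM_2^*(n^2)$. Together with (6), we get $\Lambda(m)\asymp\lambda(\sqrt m)\asymp M_2^*(m)$. This proves (a) and (c).

**Higher moments.** Use induction on $p$. The mixed terms involve only lower moments, so the same computation bounds them by $Ck^{-1/2}\Lambda(k)^p$. Then (8) gives $M_p(k)\le C_p\Lambda(k)$ at records, and hence for all $k$. Dyadic chaining along the boundary bounds $D$, because $p\sigma_1>1$.

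The same expansion shows that the total resistance of the side beads of one step has $p$-th moment at most $C_p\ell^{-1/2}\Lambda(\ell)^p$, for every integer $p\ge1$. The Burkholder–Rosenthal inequality then bounds $S$. $\square$

## 5. Uniqueness of the limit

**Proposition 10.** *The sequence $a_\ell$ is regularly varying. If the rescaled positions of finitely many boundary vertices converge to distinct points, then their matrix of resistances, divided by $a_\ell$, converges in law.*

From now on fix $\sigma$ with $1/2<\sigma<\min(\sigma_0,\sigma_1)$.

### 5.1 Good descendants

Fix a disk $U_0$ and the unit current $i$ between two of its terminals. Write $i$ as the average of a random self-avoiding path that follows the current. For a descendant $U$, let $F(U)$ be the probability that this path uses an edge of $U$, and let $\mathcal E(U)$ be the energy of $i$ in $U$.

The function $F$ decreases along lines of descent. If $\phi$ is the flux into $U$, then $F(U)\le k(U)\|\phi\|_1$. If $U$ has two terminals, with resistance $R(U)$ between them, then $\mathcal E(U)=F(U)^2R(U)$.

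Let $\mathcal O_U$ be the $\sigma$-field generated by everything outside $U$, including its perimeter and terminals. Given $\mathcal O_U$, the interior of $U$ is a fresh disk. Call $U$ *good* if it is $A$-spread and each of its terminals has a lead of resistance at least $\Lambda(|U|)/A$. Otherwise call it *bad*. Goodness is determined by $\mathcal O_U$.

**Lemma 11.** *One can choose $\varepsilon\le1/2$ and $A$ so that every large descendant $U$ satisfies*
$$\mathbb E\Big[\sum_{U'\in\mathcal L_\varepsilon(U)}w(U')\,\Big|\,\mathcal O_U\Big]\le Cw(U),\qquad\mathbb E\Big[\sum_{\substack{U'\in\mathcal L_\varepsilon(U)\\ \text{bad}}}w(U')\,\Big|\,\mathcal O_U\Big]\le\frac12w(U).$$

*Proof.* By Lemma 8(b), choose $\varepsilon$ so that the members with an old terminal contribute at most $w(U)/4$. By Lemma 8(a), the others contribute at most $C_\varepsilon|U|^\sigma$. This is at most $w(U)/4$ when $k(U)\ge4C_\varepsilon$.

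Suppose $k(U)<4C_\varepsilon$, and consider the members without old terminals. Those of perimeter at most $\delta|U|$ contribute little when $\delta$ is small. By Lemma 5, the rest w.h.p. have addresses in a fixed finite set. By Lemma 7 and Proposition 9(c), w.h.p. they are all good when $A$ is large. Uniform integrability completes the proof. $\square$

Fix these values of $\varepsilon$ and $A$. The *coarse tree* has root $U_0$, and the coarse children of $U$ are the members of $\mathcal L_\varepsilon(U)$. Perimeters at least halve at each coarse generation. So coarse nodes with perimeters in one interval $(t,2t]$ are edge-disjoint.

We use a standard fact about contraction. Let $i^0$ be the unit current after $U$ is contracted to a point, extended by zero on $U$. Let $\phi^0$ be the flux that it sends into $U$. Then $i-i^0$ is the current in the original network with sources $\phi^0$. It is orthogonal to $i^0$, whose potential is constant on $U$. In particular, contracting $U$ lowers the resistance by at most $D(U)$.

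**Lemma 12.** *For each large good $U$ there is an $\mathcal O_U$-measurable $\bar F(U)\ge F(U)$ such that*
$$\bar F(U)^2\Lambda(|U|)\le C\,\mathbb E[\mathcal E(U)\mid\mathcal O_U].$$

*Proof.* On the edges of $U$ we have $i=i-i^0$, so we may take $\bar F=A\|\phi^0\|_1$. Write $\Lambda=\Lambda(|U|)$.

Because of the leads, the energy of $i-i^0$ outside $U$ is at least $\Lambda\|\phi-\phi^0\|_\infty^2/A$. By orthogonality, this energy equals the inner product of $i-i^0$ and $i$ outside $U$. Summation by parts bounds that product by $\|\phi-\phi^0\|_1$ times the oscillation of the potential of $i$ on the terminals. The oscillation is at most $\sqrt{D(U)\mathcal E(U)}$. Hence
$$\Lambda^2\|\phi-\phi^0\|_\infty^2\le CD(U)\mathcal E(U).$$
By Proposition 9, with conditional probability at least $1/2$ we have both $D(U)\le C\Lambda$ and $\Lambda\|\phi\|_\infty^2\le C\mathcal E(U)$. On this event $\Lambda\|\phi^0\|_\infty^2\le C\mathcal E(U)$. $\square$

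### 5.2 Proof of Proposition 10

Take any two sequences $\ell_n,\tilde\ell_n\to\infty$. In the first system, measure lengths in units of $\ell_n$ and resistances in units of $\Lambda(\ell_n)$, and put $L(y)=\Lambda(y\ell_n)/\Lambda(\ell_n)$. Treat the second system in the same way, with tildes. Pass to a subsequence along which
$$\tilde L(2^{-j})/L(2^{-j})\to c_j\in(0,\infty)\qquad\text{for every }j.$$
Let $U_0,\tilde U_0$ be spread disks whose perimeters converge to the same $x>0$, and whose terminals converge to the same positions. Let $R,\tilde R$ be the resistances between a given pair of terminals. All parameters below are fixed before $n\to\infty$.

**Step 1: the coupling.** Couple the two rounds so as to minimize the expected distance between their sequences of diagrams, for a bounded metric giving the product topology. Pair children of equal rank, and repeat independently within each pair. Fill in everything else independently.

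Enlarge $\mathcal O_U$ to include the outside of the partner $\tilde U$. Given $\mathcal O_U$, each of $U$ and $\tilde U$ is still a fresh disk. By Proposition 6 and induction, the two diagrams at any fixed address are asymptotically equal in probability.

Call $U$ *matched* if the following hold: $|\tilde U|/|U|\in[1/2,2]$; the two disks have equally many terminals; and $\tilde U$ is $2A$-spread whenever $U$ is $A$-spread. Any fixed address is matched with probability tending to one.

**Step 2: transferring the current.** Let $\mathcal A$ be a random maximal antichain of descendants. Assume that its strict ancestors w.h.p. have addresses in a fixed finite set. Let $\tilde\Delta(U)\le D(\tilde U)$ be the largest resistance between terminals of $\tilde U$. We claim that
$$\tilde R\le\sum_{U\in\mathcal A\text{ matched}}F(U)^2\tilde\Delta(U)+o(1)\quad\text{in probability}.\tag9$$
We call $F(U)^2\tilde\Delta(U)$ the *cost* of $U$.

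Retain $r$ children at each strict ancestor. With probability tending to one, all retained members of $\mathcal A$ are matched, and the dust partitions in the two systems agree. So the random path in $U_0$ can be copied to $\tilde U_0$, as a sequence of passages through the corresponding members of $\mathcal A$ and through dust.

Erase loops, so that each member of $\mathcal A$, each dust bead and each deleted edge is used at most once. Realize each passage by a unit current, and average over the path. This gives a unit flow in $\tilde U_0$. By convexity its energy in $\tilde U$ is at most $F(U)^2\tilde\Delta(U)$.

Its energy in the dust is at most the sum of $D$ over the dust beads, plus the total resistance of the deleted edges. By Lemma 5 and Proposition 9, this tends to zero as $n\to\infty$ and then $r\to\infty$. Here we use $\sigma_1>1/2$. Thomson's principle gives (9).

**Step 3: stopping at scale $m$.** Let $B\ge1$, and let $m$ be small enough that $Bm<\min(x,1)/2$. Along each line of the coarse tree, stop at the first node that is either

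- (I) good, with perimeter in $(m,Bm]$, or
- (II) of perimeter at most $m$.

By Lemma 5, Step 2 applies to this antichain.

Treat $U_0$ as good, with $\bar F(U_0)=1$. A node $U$ of type II has a last good strict coarse ancestor $U^*$. This ancestor satisfies $|U^*|>Bm$ and $F(U)\le\bar F(U^*)$. By Lemma 11, given $\mathcal O_{U^*}$, the type II nodes with this ancestor have expected total weight at most $C|U^*|^\sigma$. For matched $U$,
$$\mathbb E[D(\tilde U)\mid\mathcal O_U]\le C\tilde L(m)(|U|/m)^\sigma.$$

Coarse nodes in one dyadic range have total energy at most $R$. By Lemma 12, the expected sum of $\bar F(U^*)^2L(|U^*|)$ over such a range is therefore at most $C$. Using Proposition 9(a), we obtain
$$\mathbb E[\text{cost of matched type II nodes}]\le C\tilde L(m)\,\mathbb E\sum_{U^*}\bar F(U^*)^2\Big(\frac{|U^*|}m\Big)^\sigma\le C\,\frac{\tilde L(m)}{L(m)}\,B^{\sigma-\sigma_1}.\tag{10}$$
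The constant does not depend on $m$ or $B$.

**Step 4: the ratios are bounded.** Take $x=1$, two opposite terminals, $B=1$ and $m=2^{-j}$. There are then no nodes of type I. By (9), (10) and Proposition 9(c), $c_j$ is bounded below. By symmetry it is also bounded above. Fix a limit point $c_\infty\in(0,\infty)$ of the sequence $(c_j)$. It does not depend on $x$ or on the terminals.

**Step 5: the sharp comparison.** Return to general $x$, and fix $\kappa>c_\infty$. We prove that
$$\tilde R\le\kappa R+o(1)\quad\text{in probability}.\tag{11}$$
Call a descendant $P$ *cheap* if $P$ and $\tilde P$ both have exactly two terminals and $R(\tilde P)\le\kappa R(P)$. A cheap node costs at most $\kappa\mathcal E(P)$.

For a finite set $\mathcal T$ of addresses, closed under taking ancestors, let $\mathcal E_{\mathcal T}$ be the energy in the union of the cheap nodes of $\mathcal T$. It suffices to prove (11) along a further subsequence of any given one. So assume that $e(\mathcal T)=\lim_n\mathbb E\,\mathcal E_{\mathcal T}$ exists for all $\mathcal T$. This function is increasing and bounded.

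Fix a small $\xi>0$. By (10) and Step 4, choose $B$ so that the expected type II cost is at most $\xi$, whatever the value of $m$. We will take $m=m'/\beta$, where $m'=2^{-j}$ and $c_j<(c_\infty+\kappa)/2$.

Let $U$ be a matched node of type I. Apply Lemma 7 to $U$ and to $\tilde U$, with the same address set and failure probability $\xi^2$. In each resulting lead, consider the first $J$ beads with perimeter in $(m',2m']$. By Lemma 7(b), Proposition 9(b) and Chebyshev's inequality, we can choose $J$ large, and then $\beta$ small, so that the following hold with conditional probability $1-O(\xi^2)$:

- every one of these leads contains $J$ such beads;
- their total resistance is within a factor $1\pm\delta$ of $JL(m')$ in $U$, and of $J\tilde L(m')$ in $\tilde U$;
- $D(\tilde U)\le\xi^{-1}\tilde L(|U|)$.

Here $\delta$ is small in terms of $\kappa/c_\infty$. None of these choices depends on $j$. Call $U$ *regular* when these events and those of Lemma 7 occur.

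By Cauchy–Schwarz and Step 4, $\mathbb E[D(\tilde U);U\text{ irregular}\mid\mathcal O_U]\le C\xi L(|U|)$. Type I nodes are edge-disjoint. So by Lemma 12, the matched irregular ones have expected total cost at most $C\xi$.

The order of the macroscopic beads along a lead can be read from the diagrams. By Lemma 7(b), their limiting perimeters avoid $m'$ and $2m'$. Thus, with probability tending to one, the $J$ selected beads in corresponding leads are partners, for all regular nodes at once. The cheap ones among them have total resistance at least
$$J(1-\delta)L(m')-\kappa^{-1}J(1+\delta)\tilde L(m')\ge L(m'),$$
provided $J$ was chosen large. By Lemma 7(c), one lead carries current at least $cF(U)$. Consequently every regular $U$ satisfies
$$F(U)^2\tilde\Delta(U)\le C_1\cdot(\text{energy in its selected cheap beads}),\tag{12}$$
where $C_1$ depends on $\xi$ but not on $j$.

Now choose $\mathcal T_0$ with $e(\mathcal T_0)\ge\sup e-\xi/C_1$. Then choose $j$ so large that, with probability at least $1-\xi$, every node of $\mathcal T_0$ has perimeter above $Bm$. Apply (9) to the following antichain: the maximal cheap nodes of $\mathcal T_0$, together with the stopped nodes not contained in them.

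The cheap nodes cost at most $\kappa R$ in total. The type II and irregular nodes have expected cost at most $C\xi$. With probability at least $1-\xi$, all selected beads have addresses in some fixed finite $\mathcal T\supset\mathcal T_0$. By (12), the regular nodes of the antichain then cost at most $C_1(\mathcal E_{\mathcal T}-\mathcal E_{\mathcal T_0})$, whose limiting mean is at most $\xi$. Since $\xi$ was arbitrary, (11) follows.

**Step 6: conclusion.** The coupling is symmetric, so we may exchange the two systems. This gives $\tilde R-c_\infty R\to0$ in probability, for every pair of terminals and every $x$. By Proposition 9(b) the convergence also holds in $L^1$. In particular,
$$\frac{a_{\lfloor x\tilde\ell_n\rfloor}}{\Lambda(\tilde\ell_n)}-c_\infty\frac{a_{\lfloor x\ell_n\rfloor}}{\Lambda(\ell_n)}\to0 .$$
Dividing by the case $x=1$ removes $c_\infty$. The two sequences were arbitrary, so the tight family of resistance matrices divided by $a_\ell$ has only one limit law. Likewise $a_{\lfloor x\ell\rfloor}/a_\ell$ has a positive finite limit for every $x$, which is regular variation. Its index satisfies $\zeta\ge\sigma_1>1/2$. $\square$

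## 6. The whole cluster

### 6.1 Mean volume and the bound $\zeta\le3/4$

By §2.1, the cluster of a triangulation with a general black boundary is a Boltzmann map, with vertex weight $\mathsf t$ and face weights $2^i\omega(i)$. This viewpoint is from [BCM].

We use the following consequence of the mobile bijection ([BDG]; see [Bu]). There are constants $\alpha,\gamma>0$ with this property. Consider maps with boundary length $L$ and one marked, unweighted vertex. Prescribe the increments, along the boundary, of the distance to the marked vertex. If these form a bridge with $k$ up steps, $k$ down steps and $L-2k$ level steps, the total weight is $\alpha^{2k}\gamma^{L-2k}$. The constants are finite because $\varphi$ is finite.

Summing over bridges, the generating function of marked maps is $((1-c_+z)(1-c_-z))^{-1/2}$, where $c_\pm=\gamma\pm2\alpha$.

Let $T(z)=\mathsf t^{-1}\sum W_Lz^L$. The tree coding gives $T=1+\sum_\ell Z_\ell\mathsf t^{\ell-1}(zT)^\ell$. With $x=\theta zT$, this reads $z^{-1}=\frac12+\theta(1-x)^{3/2}/x$. Differentiate the tree equation in the weight of the cluster vertices, keeping the face weights fixed. This gives
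$$\sum_{\ell\ge1}q_{\ell-1}(\mathbb E\#\mathcal C_\ell-1)x^\ell=\theta^2\sqrt{1-x}\,\Big(\frac1x+\frac12\Big)\Big[\frac1{\sqrt{(z^{-1}-c_+)(z^{-1}-c_-)}}-\frac x\theta\Big].$$

The left side converges for $|x|<1$, so $c_+\le1/2$. Since $W_L^{1/L}\to1/2$, also $c_+\ge1/2$. So $c_+=1/2$, and the right side is an algebraic function asymptotic to $c(1-x)^{-1/4}$ at $x=1$.

Any other singularity on the unit circle would be a zero of $z^{-1}-c_-$. It would cause a blow-up of order at least $1/2$, which is impossible because the coefficients are nonnegative. Singularity analysis now gives
$$\mathbb E\#\mathcal C_\ell\sim c\,\ell^{7/4}.\tag{13}$$

Since $c_+=1/2$, the numbers $2\alpha,2\gamma,2\alpha$ are the step probabilities of a lazy symmetric walk. Weight maps by $2^L$, and mark the root vertex. By Azuma's inequality, the maps with $L\le\ell^{3/2}$ that have a boundary vertex at distance at least $h$ from the root have total weight at most $C\ell^{3/2}\exp(-h^2/(2\ell^{3/2}))$.

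On the other hand, attach trees at the corners of a disk of perimeter $\ell$. The resulting maps with $L\le\ell^{3/2}$ have weight at least $cq_{\ell-1}\mathbb P(I_\ell\le\ell^{3/2})\ge c\ell^{-5/2}$. The trees are independent of the disk and do not change its distances. Taking $h=\ell^{3/4}\log\ell$ gives $a_\ell\le C\ell^{3/4}\log\ell$. Hence $\zeta\le3/4$.

### 6.2 Diameters and volumes

From now on, descendants include pendant children. Take a family of independent disks whose squared perimeters sum to $O(\ell^2)$. By Lemma 5, the expected sum of $|U|^2$ over all their descendants is $O(\ell^2)$. In particular, w.h.p. all perimeters are $O(\ell)$. Apply Proposition 9(b) with $p(\sigma_1-\sigma)\ge2$, and take a union bound. W.h.p. all descendants satisfy
$$D(U)+S(U)\le Ka_\ell(|U|/\ell)^\sigma.\tag{14}$$

Every vertex of the cluster is on the boundary of some descendant. From the boundary of a disk, one reaches the boundary of any child through the ears, one necklace child and one pendant branch. So on the event (14), the whole cluster of $U$ has resistance diameter at most $CKa_\ell\ell^{-\sigma}Y(U)$, where
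$$Y(U)=\sum_{n\ge0}\ \max_{U'\text{ in generation }n\text{ below }U}\big(|U'|^\sigma+\mathcal H_\sigma(U')\big).$$
By Lemma 5,
$$\mathbb E\,Y(U)^{2/\sigma}\le C|U|^2.\tag{15}$$
Thus conditionally independent descendants with $\sum|U|^2=o(\ell^2)$ have diameters that are uniformly $o(a_\ell)$, in probability.

Let $\mathsf V(U)$ be the number of inner vertices of $U$ in its cluster, and let $\mathsf v(|U|)$ be its mean. By (13), $\mathsf v(\ell)\sim c\ell^{7/4}$. Let $\mathsf V_n(U)$ be its conditional mean given $n$ generations of rounds.

Each increment of this martingale is a sum of conditionally independent centred terms, one for each descendant $U'$ in a generation. By Lemma 5 with $p=7/4$, the term for $U'$ has moment of order $8/7$ at most $C|U'|^2$. The von Bahr–Esseen inequality gives
$$\mathbb E|\mathsf V(U)-\mathsf V_n(U)|^{8/7}\le C\rho^n|U|^2.\tag{16}$$
In particular $\mathsf V\ge\mathsf v/2$ with probability bounded below. A large disk has arbitrarily many macroscopic children, and they are conditionally independent. So $\mathsf V(U)/|U|^{7/4}$ is tight in $(0,\infty)$ as $|U|\to\infty$.

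### 6.3 Proof of Theorem 1

Make $o$ a terminal, and take the first root edge opposite it. For $n$ generations, retain the $r$ largest necklace children and the $r$ largest pendant children of each retained disk. Call the retained disks of generation $n$ *cells*. In each round, declare the following extra terminals:

- the attachment vertex of each retained pendant disk;
- the vertices of that disk from which other retained disks hang;
- the attachment vertex of each pendant tree that contains a retained disk.

Proposition 6(b) extends to these diagrams. By the proof of Lemma 5, large pendant disks come only from macroscopic steps. The forest of such a step is coded by a random walk stopped at $-(V+1)$ and biased by $\omega$. This converges to a $3/2$-stable process stopped at a first passage time, with a uniformly integrable bias. The perimeters, ancestral relations and attachment positions of the largest disks are given by its jumps and running infima. These are almost surely continuous functionals. The limiting attachment positions on the necklace are uniform, so they can be followed as in the proof of Proposition 6.

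Keep the cells, and contract each connected component of the rest of the cluster. Let $\mathcal N_{n,r}$ be the resulting finite set of classes of terminals, with its resistance metric. Put mass $\mathsf v(|U|)$ at one terminal of each cell $U$.

The energy of a flux $\phi$ in a cell is $-\frac12\sum_{y,z}\phi(y)\phi(z)R(y,z)$, and the fluxes of a unit current are bounded. So the metric of $\mathcal N_{n,r}$ depends continuously on the terminal resistances of the cells. By Proposition 10 and conditional independence, the rescaled space $\mathcal N_{n,r}$ converges in law.

We now show that $\mathcal N_{n,r}$ approximates $\mathcal C_\ell$ when $\ell\to\infty$, then $r\to\infty$, then $n\to\infty$.

*Resistances.* The necklace dust has negligible total resistance, as in Step 2. A simple path runs along at most $2n$ pendant branches of the first $n$ generations. By (14), the disks of perimeter at most $\delta\ell$ on one branch contribute at most $Ka_\ell\delta^{\sigma-\sigma'}\ell^{-\sigma'}\mathcal H_{\sigma'}$. So the contraction changes all resistances between terminals by $o(a_\ell)$.

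*Distance to the terminals.* By Lemma 5, the squared perimeters of the cells and of the discarded children sum to $o(\ell^2)$. By (15), their diameters are uniformly $o(a_\ell)$. Together with the previous paragraph, every vertex is within $o(a_\ell)$ of a terminal of a cell.

*Mass.* Fix $n'<n$. The disks of generation $n'$ have small diameters when $n'$ is large, and their mean volumes have expected sum at most $\mathsf v(\ell)$. By (16), when $n-n'$ is large we may replace their volumes by the conditional means given generation $n$, with a small total error. By Lemma 5 with $p=5/3$, the discarded children and the boundary vertices contribute $o(\ell^{7/4})$ to these means. So the Prokhorov distance between the two rescaled measures is small.

The Gromov–Hausdorff–Prokhorov space is complete and separable, so the rescaled clusters converge in law.

The limit has more than one point by Proposition 9(c). Every point is close to a cell of small diameter and positive limiting mass, so $\mu$ has full support. On a finite subset of the limit, the approximating trace networks have conductances bounded by $1/R(y,z)$. A subsequential limit of these networks realizes the metric, so it is a resistance metric. On a compact space the associated form is regular [Ki].

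Croydon's theorem [Cr, Theorem 1.2] states that convergence of such spaces, with measures of full support, implies convergence of the associated processes under suitable isometric embeddings. We apply it after Skorokhod's representation. The rescaled walks have jumps of size at most $1/a_\ell$, so the limit has continuous paths. $\square$

## 7. Proof of Theorem 2

Put $n=\lfloor\sqrt\ell\rfloor$. Let $A_n$ be the finite cluster left after deleting the subtree of the $n$-th spine node of Kesten's tree. Let $z$ be the vertex where that subtree is attached. It separates $A_n$ from infinity.

The cluster $A_n$ consists of $n$ spine disks, with i.i.d. size-biased perimeters, and unbiased trees attached to them. The spine perimeters sum to $O(\ell)$ in probability, so there are $O(\ell)$ trees and their largest disk has perimeter $O(\ell)$. Each spine disk is crossed as a bead of type $(u,v)$ with probability $2\theta b(u,v)$. Otherwise it is entered and left at the same vertex. By (5), Proposition 9 and §6.2, the three variables
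$$\#A_n/\ell^{7/4},\qquad\operatorname{diam}_R(A_n)/a_\ell,\qquad R(o,z)/a_\ell$$
are tight in $(0,\infty)$. We finish with the standard argument for strongly recurrent graphs; compare [KM].

For the upper bound, some $y\in A_n$ has $p_t(o,y)\le1/\#A_n$. The function $p_t(o,\cdot)$ has energy at most $p_t/t$. Therefore
$$p_t\le\frac2{\#A_n}+\frac{\operatorname{diam}_R(A_n)}t.$$

For the lower bound, let $\tau$ be the hitting time of $z$. The Green function killed at $z$ is at least $R(o,z)-R(o,y)$ at $y$. Sum over $y\in A_{\lfloor\delta n\rfloor}$ with $\delta$ small. W.h.p. this gives $E_o\tau\ge c\,\ell^{7/4}a_\ell$, while $\max_{y\in A_n}E_y\tau\le C\ell^{7/4}a_\ell$. By the Markov property, $P_o(\tau>t)\ge c'$ for $t=c'\ell^{7/4}a_\ell$. Cauchy–Schwarz then gives $p_{2t}\ge c'^2/\#A_n$.

The function $p_t$ is decreasing, and $\ell^{7/4}a_\ell=\ell^{7/4+\zeta+o(1)}$. The two bounds therefore give $\log p_t/\log t\to-7/(7+4\zeta)$ in probability. $\square$
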